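\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}

\title{Functorial strong toroidalization of dominant morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

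Let $f:X\to Y$ be a dominant morphism of nonsingular varieties over a field ${\bf k}$ of characteristic zero, and let $D_X$, $D_Y$ be simple normal crossing (SNC) divisors with $f^{-1}(D_Y)\subset D_X$. One calls $f$ toroidal when it is given by monomials in formal coordinates adapted to the two divisors (see Section \ref{SecTor}). The toroidalization problem, Problem 6.2.1 of \cite{AKMW}, asks for a commutative diagram
\begin{equation}\label{eqDiagram}
\begin{array}{rcl}
X_1&\stackrel{f_1}{\longrightarrow}&Y_1\\
\Phi\downarrow&&\downarrow\Psi\\
X&\stackrel{f}{\longrightarrow}&Y
\end{array}
\end{equation}
in which $f_1$ is toroidal and the vertical arrows are products of blow ups of nonsingular centers. In the strong form of the problem, $D_X=f^{-1}(D_Y)$ and $f$ is smooth outside $D_X$. The centers must then lie in the preimages of the two divisors, and make SNCs with them.

For $Y$ a curve, the answer comes from Hironaka's theorem \cite{H1}. Morphisms of surfaces are treated in \cite{AkK}, \cite{CP} and \cite{AKMW}. Cutkosky solved the strong problem for morphisms from 3-folds to surfaces in \cite{C2}, and for dominant morphisms of 3-folds over an algebraically closed field in \cite{C3}. In higher dimensions, Ahmadian \cite{Ah} toroidalizes morphisms which are already locally toroidal.

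The construction in \cite{C3} depends on choices, such as general curves through special points. Resolution of singularities, on the other hand, can be done canonically, so that it respects group actions and leaves the good locus alone. We prove that the same is true of toroidalization, in all dimensions. In the statement, a pair is a smooth scheme of finite type with an ordered SNC divisor, and a blow up is admissible if its center is smooth and makes SNCs with that divisor. Morphisms are not assumed to be proper.

\begin{Theorem}\label{TheoremMain}
Let ${\bf k}$ be any field of characteristic zero. To every dominant morphism of pairs $f:X\to Y$ over ${\bf k}$ one can assign a diagram (\ref{eqDiagram}), with $\Phi$ and $\Psi$ products of admissible blow ups, so that the following hold.
\begin{enumerate}
\item[1.] $f_1$ is toroidal.
\item[2.] Let $V\subset Y$ be an open set over which $f$ is toroidal. Then over $V$ all centers of $\Phi$ and $\Psi$ are unions of strata. If $f$ is also flat over $V$, then no center has a point over $V$.
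\item[3.] The two sequences of blow ups commute with extension of ${\bf k}$. They also commute with pull back to any $\tilde f:\tilde X\to\tilde Y$ over $f$ such that $\tilde Y\to Y$ and $\tilde X\to X\times_Y\tilde Y$ are smooth and surjective.
\item[4.] Suppose that a logarithmic vector field $\eta$ on an open subset of $Y$ has, locally on $X$, the form $df(\xi)$ with $\xi$ logarithmic. Then $\eta$ lifts to $Y_1$, and every such $\xi$ lifts to $X_1$.
\end{enumerate}
\end{Theorem}

Under the hypotheses of the strong problem, 2 applies to $V=Y-D_Y$, so (\ref{eqDiagram}) is a strong toroidalization. We deduce an equivariant statement, which also allows singular varieties. Theorems 1.1 and 1.2 of \cite{C3} correspond to the case of 3-folds and the trivial group.

\begin{Theorem}\label{TheoremGroup}
Suppose that $f:X\to Y$ is a dominant morphism of varieties over ${\bf k}$, that $D_Y\subsetneq Y$ is a closed set containing the singular locus of $Y$, and that $f$ is smooth outside $D_X=f^{-1}(D_Y)$. Let $G$ be an algebraic group or an abstract group acting on $X$ and $Y$, with $f$ equivariant and $D_Y$ stable.

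Then there is a diagram (\ref{eqDiagram}) in which $\Phi$ and $\Psi$ are products of blow ups of nonsingular $G$-stable centers above $D_X$ and $D_Y$, the varieties $X_1$ and $Y_1$ are nonsingular, and $f_1$ is toroidal for the SNC divisors $\Phi^{-1}(D_X)$ and $\Psi^{-1}(D_Y)$. If $X,Y$ are nonsingular and $D_X,D_Y$ are SNC divisors, the centers can be chosen to make SNCs with the preimages of these divisors.
\end{Theorem}

The method uses no ample divisors and no projections, so it applies to complex manifolds which are not algebraic.

\begin{Theorem}\label{TheoremAn}
Suppose that $f:X\to Y$ is a surjective holomorphic map of compact connected complex manifolds, with ordered SNC divisors such that $f^{-1}(D_Y)\subset D_X$. Then there is a diagram (\ref{eqDiagram}), with $\Phi$ and $\Psi$ products of admissible blow ups, which satisfies 1, 4 and the first assertion of 2 of Theorem \ref{TheoremMain}. Every automorphism of $f$ which preserves the ordered divisors lifts to it. In particular, strong toroidalization holds for compact complex manifolds.
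\end{Theorem}

One would like the blow ups to avoid the whole open set over which $f$ is toroidal. This is impossible, already for a birational morphism of 3-folds.

\begin{Theorem}\label{TheoremEx}
Let $Y={\bf A}^3$, with $D_Y$ the union of the coordinate planes. There is a projective birational morphism of pairs $f:X\to Y$, with $D_X=f^{-1}(D_Y)$, which is toroidal over $Y-\{0\}$ and has no toroidalization by admissible blow ups in which $\Psi$ is an isomorphism over $Y-\{0\}$.
\end{Theorem}

Thus flatness cannot be omitted from 2 of Theorem \ref{TheoremMain}. It also follows that no construction can both commute with restriction to open subsets of $Y$ and do nothing to toroidal morphisms. Ours has the second property, so surjectivity is needed in 3. We do not know whether some other construction, which would have to modify certain toroidal morphisms, commutes with all smooth base changes.

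Several results in arbitrary dimension are known when more general modifications are permitted. Abramovich and Karu \cite{AK}, \cite{ADK} obtain a toroidal morphism with $\Phi$ an arbitrary modification. Abramovich, Temkin and W{\l}odarczyk \cite{ATW2} give a relatively functorial construction by stack theoretic blow ups, and in \cite{ATW3} they use flattening to make the modification of the base functorial for proper morphisms. Projective morphisms of complex spaces are considered in \cite{EH}. Monomialization by local blow ups is proved in \cite{C1} and \cite{BB}.

Our proof has two parts. In Section \ref{SecDiag} we blow up $X$ alone, to put the logarithmic Jacobian matrix in diagonal monomial form. In Sections \ref{SecMarked}--\ref{SecMain} we blow up both sides, to remove the last diagonal entry. Both parts rest on one device. We consider $f$ only modulo a suitable ideal. The truncated problem is preserved by more vector fields than the original one, so it can be solved by induction. Because its solution respects those vector fields, an order of vanishing attached to the original problem goes down.

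Logarithmic Fitting ideals of morphisms are studied in \cite{BBGM} and \cite{J}. The ideals by which we truncate are modelled on W{\l}odarczyk's homogenized ideals \cite{W}. Saturation under logarithmic derivations is taken from \cite{ATW1}, and orders along a foliation are used in \cite{BB} and \cite{ABTW}. The substantial results that we quote are functorial resolution and principalization, and flattening by blow ups.

\section{Notation}\label{SecNot}

A {\bf pair} is a smooth separated scheme $X$ of finite type over ${\bf k}$, not necessarily connected, with a SNC divisor $D_X=D_1+\cdots+D_s$. Here the $D_i$ are smooth divisors without common components, given in a fixed order. We call them the {\bf members} of $D_X$; they may be reducible or empty. A stratum is a component of an intersection of members. A morphism of pairs satisfies $f^{-1}(D_Y)\subset D_X$. It is dominant if each component of $X$ dominates a component of $Y$.

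An {\bf admissible blow up} has a smooth nowhere dense center which makes SNCs with $D_X$. The new members are the strict transforms of the old ones, followed by the exceptional divisor. Centers of codimension one are allowed, and affect only the divisor. Empty centers are omitted.

Ideals are coherent, and ``nonzero'' means nonzero on every component. An ideal is {\bf monomial} if it is invertible and its zero set lies in $D_X$. If a product of ideals is monomial, so is each factor. We often use one letter for a monomial ideal and a local generator of it. Ideals and submodules living on different schemes are compared after pull back to a common scheme, and the pull back is usually left out of the notation.

$T_X$ denotes the locally free sheaf of vector fields tangent to $D_X$, and $\Omega_X$ its dual. A {\bf vector field} is always a local section of $T_X$. For a submodule $\cG\subset T_X$ and an ideal $\fa$, let $\cG(\fa)$ be the ideal generated by $\fa$ and all $\xi(h)$ with $\xi\in\cG$, $h\in\fa$. Iteration gives an ascending chain $\cG^i(\fa)$, with stable value $\cG^\infty(\fa)$. We say that $\cG$ preserves $\fa$ if $\cG(\fa)=\fa$. When $\cG=T_X$ we write $\cD^i(\fa)$.

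A vector field which preserves $\fa$ preserves each $\cD^i(\fa)$. Monomial ideals are preserved by all vector fields, so a monomial factor can be taken out of $\cG^i$. Conversely, expansion in the complete local rings shows that an ideal preserved by $T_X$ is locally generated by monomials in local equations of the members.

If $X'\to X$ is a product of admissible blow ups, then $T_{X'}\subset T_X\otimes\cO_{X'}$. A vector field {\bf lifts} to $X'$ if it lies in $T_{X'}$. Taking direct images, we see that it then lifts to each intermediate stage, and preserves the ideal of each center. Thus the centers are unions of strata wherever all of $T_X$ lifts. If $\tau$ is a monomial ideal on $X'$ with $\tau T_X\subset T_{X'}$, the Leibniz rule and induction on $i$ give
\begin{equation}\label{eqLeibniz}
\tau^i\,\cD^i(\fa)\subset\cD^i(\fa\cO_{X'}).
\end{equation}

\begin{Theorem}\label{TheoremPrinc}
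To each nonzero ideal $\fa$ on a pair $X$ there is associated a product of admissible blow ups $\pi:X'\to X$, the {\bf principalization} of $\fa$, such that
\begin{enumerate}
\item[1.] $\fa\cO_{X'}$ is monomial, and its zero set is the union of the members created by the blow ups. In particular all centers lie over $V(\fa)$.
\item[2.] The sequence commutes with smooth morphisms and field extensions.
\item[3.] Every vector field which preserves $\fa$ lifts to $X'$.
\end{enumerate}
The same holds on compact complex manifolds.
\end{Theorem}

\begin{proof}
Statements 1 and 2 are functorial resolution of the marked ideal $(X,X,D_X,\fa,1)$; see Theorem 1.3 of \cite{BM2}, and \cite{BM1}, \cite{W}, \cite{K}, \cite{BMT}. That algorithm applies to complex manifolds as well, and commutes with analytification and with submersions.

Statement 3 is a well known consequence. By 2 we may suppose that ${\bf k}={\bf C}$. The local flow $U\times\Delta\to X$ of the vector field and the projection $U\times\Delta\to X$ pull back $\fa$ and the members in the same way. Hence the flow lifts to $X'$ and preserves $D_{X'}$. Its generator is the required lift.
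\end{proof}

The integral closure of $\fa$ is $\overline\fa=\pi_*(\fa\cO_{X'})$. So it commutes with smooth morphisms and field extensions, and is preserved by any vector field which preserves $\fa$.

The {\bf corank} of $\cG\subset T_X$ at $x$ is the dimension of $(T_X/\cG)\otimes{\bf k}(x)$.

\begin{Lemma}\label{LemmaCorank}
Suppose that $X'\to X$ is a product of admissible blow ups, that $x'$ lies over $x$, and that $\cG$ lifts to $X'$.
\begin{enumerate}
\item[1.] The corank of $\cG\cO_{X'}\subset T_{X'}$ at $x'$ is at most that of $\cG$ at $x$.
\item[2.] Let $\ft$ be an ideal vanishing at $x$ which is monomial on $X'$. Let $\theta$ be a vector field such that $\ft\theta$ lifts, and $\theta(z)$ is a unit at $x$ for some $z\in\ft$. Then the corank of $(\cG+\ft\theta)\cO_{X'}$ at $x'$ is less than that of $\cG$ at $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Sections of $\cG$ which are independent at $x$ are independent at $x'$, since their images under $T_{X'}\otimes{\bf k}(x')\to T_X\otimes{\bf k}(x')$ are. This proves 1. Let $\tau$ generate $\ft\cO_{X',x'}$. The field $\tau\theta$ is in the kernel of the above map. It does not vanish at $x'$, for otherwise $\tau\theta(z)\in\fm_{x'}T_{X'}(z)\subset\fm_{x'}\tau$, contradicting that $\theta(z)$ is a unit.
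\end{proof}

\section{Toroidal morphisms and their symmetries}\label{SecTor}

From now on $f:X\to Y$ is a dominant morphism of pairs. Put
$$
Q_f=\operatorname{coker}(df:T_X\to f^*T_Y).
$$
We say that $f$ is {\bf toroidal} at the points where $Q_f=0$.

This gives the usual monomial forms. Assume that ${\bf k}$ is algebraically closed, and that $f$ is toroidal at a closed point $x$. Let $u_1,\ldots,u_s,z_1,\ldots,z_l$ be regular parameters at $f(x)$ with $D_Y=V(u_1\cdots u_s)$, and let $x_1,\ldots,x_t$ define the components of $D_X$ at $x$. Then $u_a=x^{\alpha_a}\epsilon_a$, with $\epsilon_a$ a unit. Number the $u_a$ so that $\alpha_1,\ldots,\alpha_r$ is a basis of the span of all the $\alpha_a$. Multiplying the $x_i$ by formal units, we arrange that $\epsilon_a=1$ for $a\le r$. The forms $du_a/u_a$, $dz_b$ are independent in $\Omega_X\otimes{\bf k}(x)$. Hence the $x_i$, the $\epsilon_a-\epsilon_a(x)$ with $a>r$, and the $z_b$ are part of a system of formal regular parameters. So $f$ is formally a dominant toric morphism.

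If the monomials $x^{\alpha_a}$ are pairwise coprime, then the $u_a$ and $z_b$ form a regular sequence at $x$. On the other hand, a flat morphism cannot send a divisor into codimension two. Thus, over any ${\bf k}$,
\begin{equation}\label{eqFlat}
\begin{array}{c}
\text{a toroidal morphism is flat if and only if no component of $D_X$}\\
\text{maps into the intersection of two members of $D_Y$.}
\end{array}
\end{equation}

Let $\mathfrak z_f$ be the ideal of functions on $Y$ whose pull back lies in $\Fitt_0(Q_f)$ and vanishes on each component of $D_X$ which maps into the intersection of two members. Then $Y-V(\mathfrak z_f)$ is the largest open set over which $f$ is toroidal and flat. It is dense, by generic smoothness applied to $X$ and its strata.

\begin{Definition}\label{DefSym}
Let $\rho$ be a monomial ideal on $X$, or zero. A vector field $\xi$ on $X$ is a {\bf symmetry modulo $\rho$} if $df(\xi)\equiv\eta \bmod\rho T_Y$ for some vector field $\eta$ on $Y$. It is {\bf vertical} if we can take $\eta=0$.
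\end{Definition}

Trivialize $T_Y$ by the commuting frame $\theta_1,\ldots,\theta_n$ dual to the closed forms $du_a/u_a$, $dz_b$. Vector fields on $X$ then act on $f^*T_Y=\cO_X^n$ componentwise, and $df[\xi,\zeta]=\xi(df\zeta)-\zeta(df\xi)$. So if $\xi$ is a symmetry modulo $\rho$ and $A$ is the matrix $(\theta_b\eta_a)$, then
\begin{equation}\label{eqBracket}
df[\xi,\zeta]\equiv\xi(df\zeta)-A\,df\zeta\mod\rho T_Y\qquad\text{for all }\zeta\in T_X.
\end{equation}
If the columns of a matrix $B$ generate $df(T_X)+\rho T_Y$, it follows that $\xi(B)=AB+BC$ for some matrix $C$. Differentiating the minors of $B$, we see that {\it a symmetry modulo $\rho$ preserves all Fitting ideals of $Q_f/\rho Q_f$.}

\begin{Definition}\label{DefTransform}
A {\bf transform} of $f$ is a morphism of pairs $f':X'\to Y'$ over $f$, where $X'\to X$ and $Y'\to Y$ are products of admissible blow ups. For a submodule $\cM\subset T_Y$, let $\cM^f\subset T_X$ be the preimage of $\cM\cO_X$ under $df$. The transform is {\bf $\cM$-equivariant} if $\cM$ lifts to $Y'$ and $\cM^f$ lifts to $X'$. Put
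$$
\cL_f=\ker(T_Y\to f_*Q_f),
$$
and let $\lambda(f)$ be the largest corank of $\cL_f$ at a point of $Y$.
\end{Definition}

Note that $\lambda(f)=0$ exactly when $f$ is toroidal, and that 4 of Theorem \ref{TheoremMain} says that $f_1$ is $\cL_f$-equivariant. If $\cM$ preserves an ideal $\fa$, then $\cM^f$ preserves $\fa\cO_X$. An $\cM$-equivariant transform followed by an $\cM\cO_{Y'}$-equivariant one is $\cM$-equivariant. If $\cM\subset\cL_f$ and $f'$ is $\cM$-equivariant, then $\cM\cO_{Y'}\subset\cL_{f'}$. Finally, $\cL_f$ preserves $\mathfrak z_f$, since its lifts to $X$ preserve $\Fitt_0(Q_f)$ and the components of $D_X$.

\begin{Lemma}\label{LemmaInduced}
A product of admissible blow ups $Y'\to Y$ determines a transform $f':X'\to Y'$, the {\bf induced transform}, whose centers on $X$ lie over the centers on $Y$. It is $\cM$-equivariant for every $\cM$ which lifts to $Y'$.
\end{Lemma}

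\begin{proof}
For a single blow up with center $C$, principalize $I_C\cO_X$. Then $f$ lifts to a morphism of pairs. Since $\cM$ preserves $I_C$, the module $\cM^f$ preserves $I_C\cO_X$, and so it lifts. Now iterate.
\end{proof}

A {\bf cover} of $f$ is a morphism $\tilde f$ as in 3 of Theorem \ref{TheoremMain}, with the members of the divisors pulled back from $X$ and $Y$. A construction is {\bf canonical} if it commutes with covers and field extensions. For a cover, the map
\begin{equation}\label{eqCover}
T_{\tilde X}\to T_X\times_{T_Y}T_{\tilde Y}
\end{equation}
of bundles on $\tilde X$ is onto. Hence $Q_{\tilde f}$ is the pull back of $Q_f$. Scheme theoretic images commute with flat base change, and are not changed by a faithfully flat cover of the source. So $\mathfrak z_f$ is canonical, and for the same reason $\lambda(\tilde f)=\lambda(f)$. The ideals $\cD^i(\fa)$ and the induced transform are canonical too.

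\section{Construction of a diagonal morphism}\label{SecDiag}

Let $\rho$ be a monomial ideal on $X$, or zero. We say that $f$ is {\bf diagonal modulo $\rho$} if all Fitting ideals of $Q_f/\rho Q_f$ are monomial. When $\rho=0$ we just say diagonal.

We will use the following elimination step over a regular local ring $R$. For a submodule $\Lambda\subset R^n$, let $I_j(\Lambda)=\Fitt_{n-j}(R^n/\Lambda)$ be its ideal of $j\times j$ minors. If $I_1(\Lambda)=(m_1)\ne0$, then in a suitable basis
\begin{equation}\label{eqElim}
\Lambda=Rm_1e_1\oplus\Lambda_1,\qquad\Lambda_1\subset m_1R^{n-1},\qquad I_{j+1}(\Lambda)=m_1I_j(\Lambda_1).
\end{equation}
In particular, if $f$ is diagonal then locally $df(T_X)=\bigoplus_{i=1}^n\cO_Xm_ie_i$, with monomials $m_1\mid\cdots\mid m_n$.

\begin{Theorem}\label{TheoremDiag}
There is a canonical product of admissible blow ups $X'\to X$, depending on $f$ and $\rho$, such that $X'\to Y$ is diagonal modulo $\rho\cO_{X'}$, and
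\begin{enumerate}
\item[(a)] symmetries modulo $\rho$ lift to $X'$;
\item[(b)] $T_{X'}=T_X$ over the open set where $f$ is diagonal modulo $\rho$;
\item[(c)] all centers lie over $\Supp Q_f$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\kappa(x)$ be the corank at $x$ of the module of vertical symmetries modulo $\rho$. Let $\kappa(f,\rho)$ be its maximum over the points where $f$ is not diagonal modulo $\rho$, and $-1$ if there are none. In that case we do nothing. We argue by induction on $\kappa(f,\rho)$.

We will attach a pair $(q,c)$ to $(f,\rho)$, and construct a sequence of blow ups, called a round, which satisfies (a)--(c) and lowers $(q,c)$ lexicographically. By (a), (b) and Lemma \ref{LemmaCorank}, a round does not increase $\kappa(f,\rho)$. So the theorem follows by repeating rounds.

\vskip .1truein
\noindent{\bf Step 1. The invariants.} Let $F_j=\Fitt_j(Q_f/\rho Q_f)$. Let $q\ge1$ be least such that $F_j$ is monomial for all $j\ge q$. Put
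$$
\fn=F_{q-1}F_q^{-1},\qquad\cF=\{\zeta\in T_X\mid df(\zeta)\in\fn T_Y\},\qquad\fn_i=\cF^i(\fn).
$$
Let $c\ge1$ be least such that $\fn_c$ is monomial, and $c=\infty$ if there is no such integer. Define
$$
\ft=\begin{cases}\fn_{c-1}\fn_c^{-1}&\text{if }c<\infty,\\ \cO_X&\text{if }c=\infty,\end{cases}
\qquad\qquad
\fh=\rho+\sum_{i\ge0}\ft^{i+1}\fn_i .
$$
If $c<\infty$, then $\fn_i=\fn_c$ for $i\ge c$ and $\cF(\ft)=\cO_X$. Also, the terms of $\fh$ with $i\ge c$ are contained in the term with $i=c-1$.

Fix $x\in X$. Let $R=\cO_{X,x}$, with maximal ideal $\fm$, let $n$ be the dimension of the component of $Y$ through $f(x)$, and put $r=n-q$. If $r<0$ then $\fn=R$. Otherwise we apply (\ref{eqElim}) $r$ times to $\Lambda=df(T_X)+\rho R^n$, and get
\begin{equation}\label{eqNormal}
\Lambda=\bigoplus_{i\le r}Rm_ie_i\oplus\Lambda_r,\qquad\fn=I_1(\Lambda_r),\qquad\rho\subset\fn\subset(m_r).
\end{equation}
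Here $m_1\mid\cdots\mid m_r$ are monomials, and $m_0=1$. It follows that $\fh\subset\fn_\infty\subset(m_r)$, and that $f$ is diagonal modulo $\fn_\infty$ wherever this ideal is monomial. Where $\fn$ is monomial, $\ft=R$ and $\fh=\fn$.

Suppose that $\fn$ is not monomial at $x$. Then $\rho\subsetneq\fn\subsetneq(m_r)$, so the $r$ pivots can be taken among the entries of $df$. Thus there is a basis $\xi_1,\xi_2,\ldots$ of $T_X$ with
\begin{equation}\label{eqBasis}
df(\xi_i)=m_ie_i\quad(i\le r),\qquad df(\xi_j)\in\langle e_{r+1},\ldots,e_n\rangle\quad(j>r).
\end{equation}
The ideal $\fn$ is generated by $\rho$ and the coordinates of the $df(\xi_j)$ with $j>r$, and these $\xi_j$ lie in $\cF$. The quotient of $T_X$ by the vertical symmetries is $\Lambda/\rho R^n$, which by (\ref{eqNormal}) is a direct sum of $r+1$ nonzero modules. Hence
\begin{equation}\label{eqKappa}
\kappa(x)\ge r+1.
\end{equation}

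\vskip .1truein
\noindent{\bf Step 2. The round.} Let $X_1\to X$ be the principalization of $\ft\fh$, with composite $f_1:X_1\to Y$. We check that three kinds of vector fields preserve both $\ft$ and $\fh$.
\begin{enumerate}
\item[(i)] Symmetries $\xi$ modulo $\rho$. They preserve $\fn$. By (\ref{eqBracket}) and $\rho\subset\fn$ we have $[\xi,\cF]\subset\cF$. So they preserve every $\fn_i$.
\item[(ii)] Sections of $\ft\cF$. They preserve $\ft$, and they map $\ft^{i+1}\fn_i$ into $\ft^{i+1}\fn_i+\ft^{i+2}\fn_{i+1}$.
\item[(iii)] Sections of $m_i^{-1}\fh\,\xi_i$ with $i\le r$, in the situation of (\ref{eqBasis}). They preserve $\fh$ because every derivative of an element of $\fh$ lies in $(m_r)$. They preserve $\ft$ because $m_i^{-1}\fh\subset\ft$. The latter is clear if $c=\infty$, and otherwise follows from $\fh\subset\ft\fn_c\subset\ft m_r$.
\end{enumerate}
All of these lift to $X_1$, where they are symmetries modulo $\fh\cO_{X_1}$. Those in (ii) and (iii), and the vertical ones in (i), are vertical.

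We claim that $\kappa(f_1,\fh\cO_{X_1})<\kappa(f,\rho)$. Let $x_1$ lie over $x$. If $\ft$ is the unit ideal and $\fn_\infty$ is monomial at $x$, then $\fh=\fn_\infty$ and $T_{X_1}=T_X$ there, so $f_1$ is diagonal modulo $\fh$ at $x_1$. Otherwise $\fn$ is not monomial at $x$. If $c=\infty$, the $\xi_j$ with $j>r$ are among the fields (ii), so $\kappa(x_1)\le r<\kappa(x)$ by (\ref{eqKappa}). If $c<\infty$, then $\ft$ vanishes at $x$, and there are $\theta\in\cF$ and $z\in\ft$ with $\theta(z)$ a unit. Then $\kappa(x_1)<\kappa(x)$ by 2 of Lemma \ref{LemmaCorank}. This proves the claim.

By induction we may apply the theorem to $(f_1,\fh\cO_{X_1})$, and obtain $X'\to X_1$. The round is $X'\to X$. The fields (i)--(iii) lift to $X'$, so (a) holds. Over the open set where $\fn$ is monomial we have $T_{X'}=T_{X_1}=T_X$, which gives (b). Off $\Supp Q_f$ both $\ft$ and $\fh$ are unit ideals, which gives (c).

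\vskip .1truein
\noindent{\bf Step 3. The invariants drop.} We mark the objects computed on $X'$, modulo $\rho$ and for the same $q$, with a prime. Let $x'$ lie over $x$. If $\fn$ is monomial at $x$, then $F'_j$ is monomial at $x'$ for all $j\ge q-1$, as $T_{X'}=T_X$. So assume that it is not, and use (\ref{eqBasis}). Let $\tau$ and $h$ generate $\ft$ and $\fh$ in $R'=\cO_{X',x'}$.

The module $\Lambda'+hR'^n$ has principal ideals of minors. Hence (\ref{eqElim}) can be applied to $\Lambda'$ repeatedly, as long as the remaining block $B$ is not divisible by $\fm'h$. Indeed $I_1(B)+(h)$ is principal, and so equals $I_1(B)$. We end with
$$
\Lambda'=\bigoplus_{i\le s}R'm_i'e_i'\oplus B,\qquad m_1'\mid\cdots\mid m_s'\mid h,\qquad I_1(B)=h\mathfrak e,\quad\mathfrak e\subset\fm'.
$$
The image of $h^{-1}(\Lambda'\cap hR'^n)$ in $(R'/\mathfrak e)^n$ is the free summand spanned by $e_1',\ldots,e_s'$. By (iii), it contains $e_1,\ldots,e_r$. So $s\ge r$, and $F'_j$ is monomial at $x'$ for $j\ge q$. If $s>r$, then $F'_{q-1}$ is monomial at $x'$ as well.

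Suppose that $s=r$. Then $\fn'=h\mathfrak e$, and the above summand is spanned by $e_1,\ldots,e_r$. By (ii), for $j>r$ the vector $h^{-1}df(\tau\xi_j)$ lies in this summand modulo $\mathfrak e$. It also lies in $\langle e_{r+1},\ldots,e_n\rangle$, so it is zero modulo $\mathfrak e$. Since $\rho\subset\fn'$, we conclude that
$$
\tau\fn\subset\fn'\subset(h),\qquad\text{and hence}\qquad\tau\cF\subset\cF'.
$$
The Leibniz rule now gives $\rho+\tau^{i+1}\fn_i\subset\fn'_i\subset(h)$ for all $i$. Therefore $\fn'_{c-1}=(h)$ if $c<\infty$, and $\fn'_\infty=(h)$ if $c=\infty$. Thus either $q$ has dropped, or $q$ is unchanged and $c$ has dropped.

\vskip .1truein
It remains to see that the construction is canonical. The $F_j$, and so $q$ and $\fn$, commute with covers. By (\ref{eqCover}), the module $\cF$ of a cover maps onto the pull back of $\cF$. So the $\fn_i$, $c$, $\ft$ and $\fh$ commute with covers. The same is clear for field extensions. The principalization is canonical, and the remaining part of each round is canonical by induction.
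\end{proof}

\section{Marked morphisms}\label{SecMarked}

\begin{Definition}\label{DefMarked}
A {\bf marked morphism} $(f,J)$ consists of $f$ and a monomial ideal $J$ on $X$ with $JQ_f=0$. A marked morphism $(f',J')$ is a {\bf controlled transform} of $(f,J)$ if $f'$ is a transform of $f$, and there is a monomial ideal $\tau$ on $Y'$ such that
$$
\tau T_Y\subset T_{Y'},\qquad\text{and}\qquad J=\tau J'\ \text{ at every point of }V(J').
$$
\end{Definition}

A composite of controlled transforms is controlled, with the product of the ideals $\tau$. If $J=\cO_X$, then $f$ is toroidal.

By a valuation we mean a valuation of the function field of a component of $X$, trivial on ${\bf k}$, which has a center on $X$. For an ideal $\fa$, $\nu(\fa)$ is the least value of an element of $\fa$ at the center of $\nu$.

\begin{Definition}\label{DefDetect}
For a nonzero ideal $\fa$ on $Y$, put
$$
\Delta(\fa)=\sum_{i\ge1}J^i\,\cD^i(\fa)\,\cO_X.
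$$
We say that $\fa$ {\bf detects $J$ at} a valuation $\nu$ if $\nu(\fa)\ge\nu(\Delta(\fa))$. We say that $\fa$ {\bf detects} $J$ if this holds for all $\nu$, that is, if $\fa\cO_X\subset\overline{\Delta(\fa)}$.
\end{Definition}

It is enough to test divisorial valuations, and the condition is automatic when $\nu(J)=0$.

\begin{Lemma}\label{LemmaDetect}
Suppose that $(f',J')$ is a controlled transform of $(f,J)$, and that $\fa$ detects $J$ at $\nu$. Then $\fa\cO_{Y'}$ detects $J'$ at $\nu$. If $\fa\cO_{Y'}$ is monomial, then $\nu(J')=0$.
\end{Lemma}

\begin{proof}
Assume that $\nu(J')>0$. At the center of $\nu$, formula (\ref{eqLeibniz}) gives
$$
J^i\cD^i(\fa)=J'^i\tau^i\cD^i(\fa)\subset J'^i\cD^i(\fa\cO_{Y'}).
$$
So $\Delta(\fa)\subset\Delta(\fa\cO_{Y'})$, which proves the first statement. If $\fa\cO_{Y'}$ were monomial, we would have $\Delta(\fa\cO_{Y'})=J'\fa$, and hence $\nu(\fa)\ge\nu(J')+\nu(\fa)$. This is absurd.
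\end{proof}

A diagonal morphism is marked by $J=\Fitt_0(Q_f)\Fitt_1(Q_f)^{-1}$. Locally, this ideal is generated by the last diagonal entry $m_n$.

\begin{Proposition}\label{PropExist}
Suppose that $f$ is diagonal, with this marking $J$. Let $E\subset Y$ be a nowhere dense closed set, such that $f$ is toroidal and flat over $Y-E$. Then some ideal $\fb$ with $V(\fb)\subset E$ detects $J$.
\end{Proposition}

\begin{proof}
By the flattening theorem (Th\'eor\`eme 5.2.2 of \cite{RG}), there is an ideal with zero set in $E$ after whose blow up the strict transform of $X$ is flat over the base. Let $Y^\flat\to Y$ be the principalization of the product of this ideal with $I_E$. The strict transform of $X$ over $Y^\flat$ is flat. Let $X^\flat$ be its normalization, which is proper and birational over $X$. We claim that on $X^\flat$,
\begin{equation}\label{eqLattice}
T_{Y^\flat}\subset df(T_X).
\end{equation}

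Both sides are locally free submodules of $T_Y$ of full rank, because $f$ is diagonal. As $X^\flat$ is normal, it suffices to check (\ref{eqLattice}) at the generic point of a prime divisor $F$. If $F$ does not lie over $E$, then $df$ is onto there. If it does, then by flatness $F$ dominates a component of $D_{Y^\flat}$. Near a general point of $F$, the pair $(X^\flat,F)$ is then toroidal over $Y^\flat$, since the characteristic is zero. It also maps to $X$ by a morphism of pairs. So $T_{Y^\flat}=df(T_{X^\flat})\subset df(T_X)$ there, which proves the claim.

Write $Y^\flat\to Y$ as the blow up of an ideal $\fb_0$ with $V(\fb_0)\subset E$. Let $F_1,\ldots,F_l$ be the components of $D_{Y^\flat}$ over $E$. Since $\fb_0\cO_{Y^\flat}$ is relatively ample, for large $N$ there are ideals $\fb_j$ on $Y$, with $V(\fb_j)\subset E$, such that $\fb_j\cO_{Y^\flat}=\fb_0^N\cO_{Y^\flat}(-F_j)$. Put $\fb=\fb_0\fb_1\cdots\fb_l$.

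Let $\nu$ be a divisorial valuation with $\nu(J)>0$. Denote its ring, maximal ideal and residue field by $\cO_\nu$, $\fm_\nu$ and ${\bf k}(\nu)$, and let $m$ generate $J$ at its center. To a nonzero function $h$ on $Y$, regular at the center, attach the series
$$
\hat h=\sum_\alpha\frac{m^{|\alpha|}\theta^\alpha(h)}{\alpha!}\,v^\alpha\in\cO_\nu[[v_1,\ldots,v_n]],
$$
where $\theta_1,\ldots,\theta_n$ is a commuting frame of $T_Y$. The map $h\mapsto\hat h$ is multiplicative. Let $\|h\|$ be the least value of a coefficient of $\hat h$. Dividing $\hat h$ by this power of a uniformizer and reducing, we get a nonzero polynomial $\operatorname{in}(h)\in{\bf k}(\nu)[v]$. Under products, $\|\cdot\|$ adds and $\operatorname{in}$ multiplies.

For an ideal $\fa$, the least $\|h\|$ with $h\in\fa$ is the smaller of $\nu(\fa)$ and $\nu(\Delta(\fa))$. So $\fa$ detects $J$ at $\nu$ exactly when some $h\in\fa$ with least $\|h\|$ has $\operatorname{in}(h)$ nonconstant. Consequently, a product detects $J$ at $\nu$ as soon as one factor does.

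Suppose then that no $\fb_j$ detects $J$ at $\nu$. Let $\delta=m\theta$ with $\theta\in T_Y$. Then $\nu(\delta h)>\nu(\fb_j)$ for all $h\in\fb_j$. Choose $h_j\in\fb_j$ of least value. Near the center of $\nu$, the module $\Omega_{Y^\flat}$ is generated by
\begin{itemize}
\item the pull back of $\Omega_Y$,
\item the forms $d(h/h_0)$ with $h\in\fb_0$, and
\item the forms $d\log(h_j/h_0^N)$ with $1\le j\le l$.
\end{itemize}
On each of these, $\delta$ takes a value in $\fm_\nu$. Thus $mT_Y\subset\fm_\nu T_{Y^\flat}\subset\fm_\nu\,df(T_X)$, by (\ref{eqLattice}). This is impossible, since $m=m_n$ and $df(T_X)=\bigoplus\cO_Xm_ie_i$.
\end{proof}

\section{Construction of controlled transforms}\label{SecControl}

In this section we fix $\lambda\ge1$, and assume that Theorem \ref{TheoremMain} has been proved for all morphisms $g$ with $\lambda(g)<\lambda$. We are given the following data:
\begin{itemize}
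\item a marked morphism $(f,J)$;
\item a union $E$ of members of $D_Y$, such that $f$ is toroidal and flat over $Y-E$ and $V(J)\subset f^{-1}(E)$;
\item a coherent submodule $\cL\subset\cL_f$, of corank at most $\lambda$ at every point.
\end{itemize}
An ideal on $Y$ is {\bf allowed} if it is preserved by $\cL$ and its zero set lies in $E$. A controlled transform is {\bf good} if it is $\cL$-equivariant and all its centers lie over $E$. After a good transform, the preimage of $E$ and the module $\cL\cO_{Y'}$ give data of the same kind. The constructions below do not depend on $\cL$, which serves only to justify the appeals to induction.

\begin{Proposition}\label{PropStep}
Suppose that $\ft$ and $\fc$ are allowed ideals, that $\cD(\ft)=\cO_Y$, and that $\ft T_Y$ preserves $\fc$. Then there is a canonical good transform such that $\ft\cO_{Y'}$ and $\fc\cO_{Y'}$ are monomial, and $\ft T_Y\subset T_{Y'}$.
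\end{Proposition}

\begin{proof}
Put $\cM=\cL+\ft T_Y$. It preserves $\ft$ and $\fc$.

\vskip .1truein
\noindent{\bf Step 1. Preparation of $X$.} Let $X_1\to X$ be the principalization of $J+\ft\cO_X$, with composite $f_1:X_1\to Y$. This ideal is preserved by $\cL^f$, and by every $\xi$ with $df(\xi)\in JT_Y$. These fields lift, so $JQ_{f_1}=0$. At each point of $X_1$, one of the ideals $J$ and $\ft$ contains the other. Hence
\begin{equation}\label{eqMeet}
(J\cap\ft\cO_{X_1})\,T_Y\subset df_1(\cM^{f_1}).
\end{equation}
Let $X_2\to X_1$ be the principalization of $\ft\cO_{X_1}$. It is $\cM$-equivariant. Write $f_2:X_2\to Y$ for the composite, and $\tau=\ft\cO_{X_2}$.

\vskip .1truein
\noindent{\bf Step 2. The truncation of $f_2$ modulo $\tau$.} Let $s_i$ be the section of $\cO_Y(D_i)$ which defines the member $D_i$. Let $P$ be the scheme of triples $(x,y,(\phi_i))$, where $x\in X_2$, $y\in Y$, and $\phi_i$ is an isomorphism between the fibers of $\cO_Y(D_i)$ at $f_2(x)$ and $y$ which takes $s_i(f_2(x))$ to $s_i(y)$. Write $p$ and $g$ for the projections to $X_2$ and $Y$, and give $P$ the divisor $p^{-1}(D_{X_2})$.

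In terms of local equations $u_i$ of the members, $P$ is defined by $u_i(y)=\phi_i\,u_i(f_2(x))$, with $\phi_i$ invertible. So $p$ is smooth, $dg$ maps $T_{P/X_2}$ isomorphically onto $g^*T_Y$, and
\begin{equation}\label{eqMembers}
g^{-1}(D_i)=p^{-1}f_2^{-1}(D_i)\qquad\text{for all }i.
\end{equation}
The graph of $f_2$ gives a section $\sigma$ of $p$, with ideal $I_\sigma$. Define
$$
W=\operatorname{Spec}_P\ \cO_P[\tau^{-1}I_\sigma].
$$
We keep the letters $p$, $g$, $\sigma$ for the maps induced on $W$, and give $W$ the divisor $p^{-1}(D_{X_2})$.

Away from $V(\tau)$ we have $W=P$. Near a point over $V(\tau)$, take parameters $u_a,z_b$ on $Y$ as in Section \ref{SecTor}. Then $W$ has coordinates $v_a,v_b$ relative to $X_2$, which vanish on $\sigma$, and
$$
g^*u_a=(1+\tau v_a)\,f_2^*u_a,\qquad g^*z_b=f_2^*z_b+\tau v_b.
$$
So $p$ is smooth, $g:W\to Y$ is a dominant morphism of pairs, and
\begin{equation}\label{eqVertical}
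dg(T_{W/X_2})=\tau\,g^*T_Y.
\end{equation}
Since $\tau$ is monomial, the pull backs under $g$ and $f_2\circ p$ of any function, and of any logarithmic 1-form, agree modulo $\tau$. We draw three conclusions.
\begin{enumerate}
\item[(i)] $\cM\subset\cL_g$. Indeed $g^*\ft\subset\tau\cO_W$ and $\cL\subset\cL_{f_2}$, while by (\ref{eqVertical}) the image of $dg$ can be computed modulo $\tau$.
\item[(ii)] Near $\sigma(X_2)$, the module $\cM^g$ contains $T_{W/X_2}$ and every lift to $W$ of a section of $\cM^{f_2}$. Indeed $g^*\ft\subset\tau\cO_W$ restricts to $\tau$ on the section, so the two ideals are equal near it. Now use (\ref{eqVertical}).
\item[(iii)] $g$ is toroidal and flat over $Y-E$. By (\ref{eqMembers}), $g^{-1}(E)=p^{-1}f_2^{-1}(E)$, and this set contains $V(\tau)$. So $g$ is toroidal over $Y-E$. Flatness follows from (\ref{eqFlat}), (\ref{eqMembers}) and the flatness of $f_2$ over $Y-E$.
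\end{enumerate}

\vskip .1truein
\noindent{\bf Step 3. Toroidalization of the truncation.} Let $Y_1\to Y$ be the principalization of $\ft\fc$, and let $g_1:W_1\to Y_1$ be the induced transform of $g$. It is $\cM$-equivariant, so $\cM\cO_{Y_1}\subset\cL_{g_1}$ by (i).

Over $Y-V(\ft)$ the corank of $\cM\cO_{Y_1}$ is zero. Over $V(\ft)$ it is less than $\lambda$, by $\cD(\ft)=\cO_Y$ and 2 of Lemma \ref{LemmaCorank}. Thus $\lambda(g_1)<\lambda$. We apply Theorem \ref{TheoremMain} to $g_1$, and get a toroidal morphism $g':W'\to Y'$. It is an $\cM$-equivariant transform of $g$, and by (iii) all of its centers lie over $E$. In particular $\ft T_Y\subset T_{Y'}$.

\vskip .1truein
\noindent{\bf Step 4. Restriction to the section.} By (ii), the first center $C$ of $W'\to W$ is tangent to $T_{W/X_2}$ near the section. In characteristic zero, an ideal of $\hat\cO_{X_2,x}[[v]]$ which is stable under all the $\partial/\partial v$ is extended from $\hat\cO_{X_2,x}$. So near the section $C=p^{-1}(\sigma^{-1}(C))$. Thus $\sigma^{-1}(C)$ is an admissible center in $X_2$, and near the section the blow up of $C$ is the pull back of its blow up.

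The same argument applies to each later center. We obtain a product of admissible blow ups $X'\to X_2$ and an embedding $X'\subset W'$, near which $W'=W\times_{X_2}X'$. Let $f':X'\to Y'$ be the restriction of $g'$. Along $X'$ we have $T_{W'}=T_{X'}\oplus T_{W/X_2}$. Since $g'$ is toroidal, (\ref{eqVertical}) gives
\begin{equation}\label{eqSum}
f'^*T_{Y'}=df'(T_{X'})+\tau T_Y.
\end{equation}

By (ii), a section of $\cM^{f_2}$ has a lift to $W$ which lifts further to $W'$. Projecting to $T_{X'}$, we see that $\cM^{f_2}$ lifts to $X'$. Hence $\cM^{f_1}$ lifts to $X'$, and $f'$ is an $\cL$-equivariant transform of $f$.

On $X'$ the monomial ideals $J$ and $\tau$ are comparable at each point. Define $J'$ by $\tau J'=J\cap\tau$. Then $J=\tau J'$ along $V(J')$. By (\ref{eqMeet}) we have $J'\tau T_Y\subset df'(T_{X'})$, so $J'Q_{f'}=0$ by (\ref{eqSum}). Thus $(f',J')$ is a good transform.

\vskip .1truein
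\noindent{\bf Step 5. The construction is canonical.} Everything commutes with field extensions. Given a cover, Step 1 commutes with it, and we get a map $\tilde W\to W\times_Y\tilde Y$ which respects the sections. Both schemes are smooth over $X_2$, so we can test smoothness and surjectivity on the fibers over points $x\in X_2$.

If $x\notin V(\tau)$, the map is a base change of $\tilde X_2\to X_2$. If $x\in V(\tau)$, the fiber of $W$ is the vector space $\tau T_Y\otimes{\bf k}(x)$. The map is then made up of the smooth surjection $(\tilde X_2)_x\to\tilde Y_{f_2(x)}\otimes{\bf k}(x)$ and the linear surjection $\tau T_{\tilde Y}\to\tau T_Y$. So $\tilde g$ is a cover of $g$. Step 3 commutes with it by induction, and then so does Step 4.
\end{proof}

\begin{Proposition}\label{PropPrinc}
For every allowed ideal $\fa$ there is a canonical good transform such that $\fa\cO_{Y'}$ is monomial.
\end{Proposition}

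\begin{proof}
Let $c$ be least such that $\cD^c(\fa)$ is monomial, and $c=\infty$ if there is no such integer. If $c=0$ there is nothing to do. Otherwise put
$$
\ft=\begin{cases}\cD^{c-1}(\fa)\,\cD^c(\fa)^{-1}&\text{if }c<\infty,\\ \cO_Y&\text{if }c=\infty,\end{cases}
\qquad\qquad\fc=\sum_{i\ge0}\ft^i\,\cD^i(\fa).
$$
These ideals are allowed, $\cD(\ft)=\cO_Y$, and $\ft T_Y$ preserves $\fc$. Apply Proposition \ref{PropStep}.

If $c<\infty$, the terms of $\fc$ with $i\ge c$ are contained in the term with $i=c-1$. So by (\ref{eqLeibniz}),
$$
\fc\cO_{Y'}\subset\cD^{c-1}(\fa\cO_{Y'}).
$$
The reverse inclusion holds because $\fa\subset\fc$ and $\fc\cO_{Y'}$ is monomial. If $c=\infty$, we get $\cD^\infty(\fa\cO_{Y'})=\fc\cO_{Y'}$ in the same way. In both cases $c$ has dropped, and we repeat.
\end{proof}

\section{Toroidalization}\label{SecMain}

Lemma \ref{LemmaDetect} suggests that we apply Proposition \ref{PropPrinc} to the ideal $\fb$ of Proposition \ref{PropExist}. But $\fb$ is not canonical, and need not be allowed. We use it only to show that a canonical procedure stops.

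For data as in Section \ref{SecControl} and an allowed ideal $\fa$, put
$$
\Gamma(\fa)=\{h\in\fa\mid f^*h\in\overline{\Delta(\fa)}\}.
$$
This is a coherent ideal. Its formation is canonical, and local on $Y$.

It is also allowed. It is the unit ideal off $E$. If $\eta\in\cL$, then locally on $X$ we have $\eta=df(\xi)$. The field $\xi$ preserves $\Delta(\fa)$, hence its integral closure, and $f^*(\eta h)=\xi(f^*h)$. So $\eta$ preserves $\Gamma(\fa)$.

Finally, if $\fb$ detects $J$ and $\fb\subset\fa$ on an open set, then $\fb\subset\Gamma(\fa)$ on that set.

\begin{Theorem}\label{TheoremStop}
In the situation of Section \ref{SecControl}, suppose that some ideal $\fb$ with $V(\fb)\subset E$ detects $J$. Then there is a canonical good transform $(f',J')$ with $J'=\cO_{X'}$.
\end{Theorem}

\begin{proof}
We construct good transforms $(f_n:X_n\to Y_n,\,J_n)$, starting with $(f_0,J_0)=(f,J)$. Let $E_n$ be the preimage of $E$, and $\Gamma_n$ the operator $\Gamma$ for $(f_n,J_n)$. For $i\le n$, let $S_{i,n}$ be the finite set of ideals $\Gamma_i^l(\fs)$ on $Y_i$, where
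\begin{itemize}
\item $0\le l\le n$,
\item $\fs$ is a sum of ideals $\cO_{Y_i}(-\sum a_jD_j)$, with $D_j$ the members of $D_{Y_i}$ and $0\le a_j\le n$, and
\item $V(\fs)\subset E_i$.
\end{itemize}
All these ideals are allowed. If $J_n=\cO_{X_n}$ we stop. Otherwise we get $(f_{n+1},J_{n+1})$ by applying Proposition \ref{PropPrinc} to the product of the pull backs to $Y_n$ of all ideals in $S_{0,n},\ldots,S_{n,n}$. The procedure is canonical. Suppose that it never stops.

The sets $\{\nu\mid\nu(J_n)>0\}$ are nonempty, closed and decreasing in the Zariski--Riemann space of $X$, which is quasi-compact \cite{ZS}. So there is a valuation $\nu$ with $\nu(J_n)>0$ for all $n$. These values do not increase, and the value group has finite rank. Hence there is an $i$ such that the $\nu(J_n)$ with $n\ge i$ all generate the same convex subgroup.

Replace $\nu$ by its image modulo the largest convex subgroup which does not contain $\nu(J_i)$. We still have $\nu(J_n)>0$ for all $n$. In addition, every positive value now has a multiple which exceeds $\nu(J_i)$. Let $x\in X_i$ and $y\in Y_i$ be the centers of $\nu$.

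By Lemma \ref{LemmaDetect}, $\fb_i=\fb\cO_{Y_i}$ detects $J_i$. Choose $c\ge1$ with $\cD^c(\fb_i)=\cD^\infty(\fb_i)$. This ideal is generated by monomials near $y$, and contains a power of the ideal of $E_i$. So near $y$ it equals one of the ideals $\fs$ used in $S_{i,n}$, for all large $n$. Put $\fa_l=\Gamma_i^l(\fs)$. These ideals decrease with $l$, and $\fb_i\subset\fa_l\subset\fs$ near $y$.

In the Noetherian local ring $\cO_{X_i,x}$, consider the decreasing ideals $A_l=\fa_l+\Delta(\fa_l)$. They satisfy
$$
J_i^c\,\fs\subset A_l\subset\fs .
$$
Choose $N$ with $N\nu(\fm_x)>c\,\nu(J_i)$. Then $\nu(\fm_x^N\fs)>\nu(A_l)$ for all $l$. The module $\fs\cO_{X_i,x}/\fm_x^N\fs$ has finite length, so for some $l$ we have $A_l\subset A_{l+1}+\fm_x^N\fs$. For this $l$,
$$
\nu(\fa_l)\ge\nu(A_l)=\nu(A_{l+1})\ge\nu(\Delta(\fa_l)).
$$
The last inequality holds because $\fa_{l+1}\subset\overline{\Delta(\fa_l)}$ and $\Delta(\fa_{l+1})\subset\Delta(\fa_l)$.

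So $\fa_l$ detects $J_i$ at $\nu$. For large $n$ it belongs to $S_{i,n}$, and thus is monomial on $Y_{n+1}$. By Lemma \ref{LemmaDetect}, $\nu(J_{n+1})=0$. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TheoremMain}.}
We use induction on $\lambda=\lambda(f)$. If $\lambda=0$, then $f$ is toroidal and we do nothing. Suppose that $\lambda\ge1$.

First principalize $\mathfrak z_f$, and pass to the induced transform. The preimage $E$ of $V(\mathfrak z_f)$ is then a union of members, and the morphism is toroidal and flat over its complement. Next apply Theorem \ref{TheoremDiag} with $\rho=0$. Both steps are canonical, and all their centers lie over $V(\mathfrak z_f)$. They are $\cL_f$-equivariant, since $\cL_f$ preserves $\mathfrak z_f$ and $\cL_f^f$ is generated by symmetries.

We now have a diagonal morphism with its marking $J$. Together with $E$ and the pull back $\cL$ of $\cL_f$, it forms data as in Section \ref{SecControl}, by Lemma \ref{LemmaCorank}. By Proposition \ref{PropExist} and Theorem \ref{TheoremStop}, it has a canonical good transform $f_1$ whose marking is the unit ideal. Thus $f_1$ is toroidal.

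The whole construction is canonical and $\cL_f$-equivariant, and all its centers lie over $V(\mathfrak z_f)$. This proves 1, 3, 4 and the second assertion of 2. If $f$ is toroidal over $V$, then $\cL_f=T_Y$ and $\cL_f^f=T_X$ over $V$. So all vector fields lift there, and the centers are unions of strata. \qed

\vskip .1truein
\noindent{\bf Proof of Theorem \ref{TheoremGroup}.}
A sequence of blow ups which is constructed canonically from $G$-stable data has $G$-stable centers. For an abstract group, this is because each element defines a cover. For an algebraic group, we compare the two covers $G\times X\to G\times Y$ given by the projections and by the actions.

It is therefore enough to reach, by blow ups of the stated kind, a morphism of pairs whose members are $G$-stable and whose divisors are the preimages of $D_X$ and $D_Y$. Theorem \ref{TheoremMain} then finishes the proof, with 2 applied to the complement of the divisor of the target.

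In general, apply functorial resolution by nonsingular centers (Theorem 1.1 of \cite{BM2}) to $X$ and $Y$. Its centers lie over the singular loci, and so over $D_X$ and $D_Y$. Then principalize the pull back of the ideal of $D_Y$ on each resolution, starting from the empty divisor.

If $X,Y$ are nonsingular and $D_X,D_Y$ are SNC divisors, do the following on each side instead. Blow up the strict transform of the locus of points which lie on at least $j$ components, for decreasing $j\ge2$. The strict transform of the divisor is now smooth. Take it and the successive exceptional divisors as the members.

In both cases we recover a morphism of pairs by principalizing, one after another, the pull backs to the source of the ideals of the centers used on the target. \qed

\section{Compact complex manifolds}\label{SecAn}

\noindent{\bf Proof of Theorem \ref{TheoremAn}.}
The manifold $W$ of Section \ref{SecControl} is not compact, so we prove the theorem for a larger class of maps. The target $Y$ is compact. The source $X$ is the complement of a nowhere dense analytic set in a compact pair $\overline X$, and $f$ extends to a morphism of pairs $\overline f:\overline X\to Y$ which is surjective on each component. All ideals and modules on $X$ are required to extend coherently to $\overline X$. We first check that the constructions stay within this class.

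Ascending chains of such ideals stabilize, because $\overline X$ is compact. The principalization of such an ideal is the restriction of the principalization of an extension. So it is finite, and by functoriality it does not depend on the extension. The ideals in Section \ref{SecDiag} are formed by taking Fitting ideals, quotients, preimages, derivatives, sums and products. These operations can be performed on $\overline X$.

To see that $\cL_f$ is coherent, divide $Q_{\overline f}$ by its subsheaf of sections supported in $\overline X-X$. Then $\cL_f$ is the kernel of the map from $T_Y$ to the direct image of this quotient, which is coherent by Grauert's theorem.

The space $P$ is a closed subspace of a product of ${\bf C}^*$-bundles over $X_2\times Y$, and $W$ is Zariski open in a blow up of $P$. So $W$ is Zariski open in a compact space over $\overline X_2\times Y$. Resolution of singularities \cite{BM1}, with centers outside $W$, makes this space a pair over $Y$. The centers obtained in Step 4 of Proposition \ref{PropStep} have analytic closures. After blow ups at infinity these closures become admissible centers, so the restricted sequence also extends.

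With this understood, Sections \ref{SecNot}, \ref{SecTor}, \ref{SecDiag} and \ref{SecControl} apply as written, with two changes. We omit the set $E$, the ideal $\mathfrak z_f$, and all assertions about them, so that an allowed ideal is any nonzero ideal preserved by $\cL$. We take ``canonical'' to mean compatible with isomorphisms.

We define ``$\fa$ detects $J$'' by the inclusion $\fa\cO_X\subset\overline{\Delta(\fa)}$. It can be tested by orders of vanishing along prime divisors on a modification of $\overline X$ on which $\Delta(\fa)$ is principal. Lemma \ref{LemmaDetect} and the proof of Proposition \ref{PropExist} hold for these orders. In the latter, we use Hironaka's flattening theorem \cite{H2} for $\overline f$, which makes its strict transform flat after finitely many blow ups of $Y$ with nowhere dense centers. For $E$ we take any nowhere dense analytic set which contains their images, and off which $f$ is toroidal. Thus, once $f$ is diagonal, some nonzero ideal detects $J$.

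Theorem \ref{TheoremStop} is replaced by a shorter argument. A sum of ideals which detect $J$ detects $J$. As $Y$ is compact, there is a largest such ideal $\fa$. It is nonzero, and compatible with isomorphisms. Let $\fa'=\cL^\infty(\fa)$. The ideal $\overline{\Delta(\fa')}$ contains $\fa\cO_X$, and is preserved by the local lifts of the sections of $\cL$. So it contains $\fa'\cO_X$. Hence $\fa'$ detects $J$, so that $\fa'=\fa$ and $\fa$ is allowed.

Apply Proposition \ref{PropPrinc} to $\fa$. By Lemma \ref{LemmaDetect} the resulting marking is the unit ideal, so the resulting morphism is toroidal. This completes the induction on $\lambda(f)$. As before, the first assertion of 2 follows from 4.

If $D_X=f^{-1}(D_Y)$ and $f$ is smooth outside $D_X$, there are no strata over $Y-D_Y$. So all centers lie over $D_Y$, and we have a strong toroidalization. \qed

\section{An example}\label{SecEx}

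\noindent{\bf Proof of Theorem \ref{TheoremEx}.}
Let $u,v,w$ be the coordinates on $Y$. Blow up the line $u=v=0$. In the chart with coordinates $u$, $s=v/u$, $w$, blow up the point $u=w=0$, $s=1$, and let $F$ be the exceptional divisor of this second blow up. Let $f:X\to Y$ be the composite. The first center is a stratum and the second lies over the origin, so $f$ is toroidal over $Y-\{0\}$. Consider the form
$$
\omega=\frac{du}u\wedge\frac{dv}v\wedge\frac{dw}w=\frac{du}u\wedge\frac{ds}s\wedge\frac{dw}w .
$$
Since $s-1$ vanishes on $F\subset D_X$, the form $\omega$ vanishes along $F$ as a section of $\wedge^3\Omega_X$.

Suppose that $f_1:X_1\to Y_1$ is a toroidalization with $\Psi$ an isomorphism over $Y-\{0\}$. Then $\Psi$ is the blow up of an ideal $\mathfrak q$ with $V(\mathfrak q)\subset\{0\}$. Let $y_1$ be the point over the origin on the strict transform of the $w$-axis.

The strict transforms of $u=0$ and $v=0$ pass through $y_1$. So does a third component of $D_{Y_1}$, because $w$ vanishes at $y_1$ but not on the axis. Let $u_1,v_1,w_1$ be local equations of these three components. Up to units,
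$$
u=u_1w_1^\alpha,\qquad v=v_1w_1^\beta,\qquad w=w_1^\gamma,\qquad\gamma>0.
$$
Hence $\omega$ generates $\wedge^3\Omega_{Y_1}$ at $y_1$. As $f_1$ is toroidal, $\omega$ generates $\wedge^3\Omega_{X_1}$ at every point over $y_1$.

Now take the arc $t\mapsto(t^N,\,t^N(1+t),\,t)$, with $N$ greater than the order of $\mathfrak q$ along the $w$-axis. It agrees with the axis modulo $t^N$, so its lift to $Y_1$ passes through $y_1$. Along it $s=1+t$, so its lift to $X$ passes through $F$. Its lift to $X_1$ therefore passes through a point which lies over both $y_1$ and $F$. At that point $\omega$ both generates $\wedge^3\Omega_{X_1}$ and vanishes, a contradiction. \qed

\section{List of technical terms}

\noindent
admissible blow up, corank, lift, member, monomial ideal, pair: Section \ref{SecNot}\\
allowed ideal, good transform: Section \ref{SecControl}\\
canonical, cover: end of Section \ref{SecTor}\\
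controlled transform, marked morphism: Definition \ref{DefMarked}\\
detects, $\Delta(\fa)$: Definition \ref{DefDetect}\\
diagonal modulo $\rho$: Section \ref{SecDiag}\\
equivariant transform, $\cL_f$, $\lambda(f)$, $\cM^f$: Definition \ref{DefTransform}\\
$\Gamma(\fa)$: Section \ref{SecMain}\\
induced transform: Lemma \ref{LemmaInduced}\\
principalization: Theorem \ref{TheoremPrinc}\\
symmetry modulo $\rho$: Definition \ref{DefSym}\\
toroidal, $Q_f$, $\mathfrak z_f$: beginning of Section \ref{SecTor}

\end{document}
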